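\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defin}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\de{\partial}
\def\e{\varepsilon}
\def\Lop{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Graphs with prescribed Levi mean curvature]{Smoothness of Lipschitz graphs with prescribed\\ Levi mean curvature in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We study the prescribed Levi mean curvature equation for graphs in $\CC^{n+1}$. This equation is in non-divergence form and is elliptic only along $2n$ horizontal directions. Both its coefficients and its vector fields depend on the gradient of the solution. We prove that every locally Lipschitz viscosity solution is $C^\infty$, with interior estimates, when the curvature is smooth and nowhere zero. No condition of Cordes--Landis type and no pseudoconvexity are assumed. The case $n=1$ is a theorem of Citti, Lanconelli and Montanari \cite{CLM}.

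\section{Introduction}

The normalized eigenvalues of the Levi form of a real hypersurface of $\CC^{n+1}$ are the complex counterpart of its principal curvatures. Their average is the Levi mean curvature (see \cite{BG,ML}). Let $\Omega\subseteq\CC^n\times\R$ be open, with points $x=(z,t)$, and consider the graph $\{(z,w):w=t+iu(z,t)\}$ of a function $u:\Omega\to\R$. For $j,k=1,\dots,n$ put
\begin{equation}\label{fields}
c_j=\frac{2iu_{z_j}}{1-iu_t},\qquad Z_j=\de_{z_j}+\frac{c_j}{2}\de_t,\qquad g^{j\bar k}=\delta_{jk}-\frac{\bar c_jc_k}{1+|c|^2}.
\end{equation}
The graph has Levi mean curvature $K$ exactly when
\begin{equation}\label{levi}
\sum_{j,k=1}^ng^{j\bar k}(Z_j\bar Z_k+\bar Z_kZ_j)u=nK(x,u)\Big(\frac{1+|c|^2}{1+u_t^2}\Big)^{1/2}.
\end{equation}
In terms of the real and imaginary parts of the $Z_j$'s, the left-hand side is a horizontally elliptic operator $\sum a_{ij}X_iX_j$, built on $2n$ vector fields in $\R^{2n+1}$.

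The Levi curvature equations are a principal motivation for the study of such operators (see \cite{BBLU}). Using the axiomatic method of \cite{FGL}, invariant Harnack inequalities independent of the regularity of $(a_{ij})$ were proved by Guti\'errez and Tournier \cite{GT} in the Heisenberg group and by Tralli \cite{T} in H-type groups. Both assume a Cordes--Landis bound on the eigenvalues; see also \cite{AGT}. For kinetic operators this restriction was recently removed \cite{HZ,LM}. All these results concern fixed smooth vector fields. For a Lipschitz solution of \eqref{levi}, the vector fields themselves are merely bounded and measurable. Moreover, if $n\ge2$, the ratio of the extreme eigenvalues of $(a_{ij})$ is $1+|c|^2$, which can be arbitrarily large.

Lipschitz solutions are what the existence theory provides: see Slodkowski and Tomassini \cite{ST} for $n=1$, and Martino and Montanari \cite{MM} in higher dimension. For $n=1$ and $K\neq0$, their smoothness was proved by Citti, Lanconelli and Montanari \cite{CLM}. In that case the equation prescribes the whole Levi form, hence the commutator of the vector fields. For $n\ge2$ it prescribes only a trace. To our knowledge, the smoothness results available for equations of Levi type in these dimensions start from $C^{2,\alpha}$ solutions \cite{CM,MLa}. For the determinant of the Levi form there are in fact non-smooth Lipschitz solutions \cite{GLM}. Our main result settles the problem for the mean curvature in all dimensions.

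\begin{teo}\label{main}
Let $n\geq1$ and let $K\in C^\infty(\Omega\times\R)$ be nowhere zero. Every locally Lipschitz viscosity solution $u$ of \eqref{levi} belongs to $C^\infty(\Omega)$. Moreover, if $|u|+|Du|\le\Lambda$ in $\Omega$, then for every $\Omega'\Subset\Omega$ and $\nu\in\mathbb N$
$$\|u\|_{C^\nu(\Omega')}\le C,$$
where $C$ depends only on $n,\nu,\Lambda,K,\Omega'$ and $\Omega$.
\end{teo}

The elliptic regularization, the nonlinear vector fields and the unknown $v=\arctan u_t$ come from \cite{ST,C,CLM}. Our proof has three main steps. First, a barrier argument shows that $c$ is continuous, essentially because a graph cannot contain two different complex hyperplanes through a point. Thus the small oscillation of the coefficients, which a Cordes--Landis condition would impose, follows from the equation. Second, we bound the whole Levi form. Third, a blow-up with the Heisenberg dilations reduces the theorem to a Liouville property for $v$.

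In Section \ref{defprel} we fix the notation, state a compactness theorem for the regularized equation, and deduce Theorem \ref{main} from it. Section \ref{bound} contains the first two steps. In Section \ref{mais} we prove the Liouville property and the compactness theorem. Section \ref{excom} discusses the hypotheses.

\section{Definitions and preliminaries}\label{defprel}

Repeated indices are summed, and $D$ is the Euclidean gradient. The letters $C$ and $\gamma$ denote large and small positive constants. For a smooth $u$ we regard $w=t+iu$ as a function on $\Omega$, and we put
$$v=\arctan u_t,\quad \tau=e^{iv},\quad T=\cos v\,\de_t,\quad b_j=Z_jv,\quad \sigma=Tv,\quad L_{j\bar k}=-i\bar\tau\,\bar Z_kc_j .$$
Then $Z_jw=c_j$, $Z_j\bar w=0$ and $Tw=\tau$. A commutator of two of the fields $Z_j,\bar Z_j,T$ annihilates $z$ and $\bar z$, so it is a multiple of $T$. Evaluating it on $w$ and $\bar w$, we find $Tc_j=2i\tau b_j$ and
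\begin{equation}\label{comm}
[Z_j,Z_k]=0,\qquad [Z_j,\bar Z_k]=-iL_{j\bar k}T,\qquad [Z_j,T]=-ib_jT .
\end{equation}
In particular $L$ is Hermitian. Applying \eqref{comm} to $v$ gives
\begin{equation}\label{commv}
Z_j\bar b_k-\bar Z_kb_j=-i\sigma L_{j\bar k},\qquad Tb_j=Z_j\sigma+i\sigma b_j .
\end{equation}
Let $S_{j\bar k}=Z_j\bar Z_k+\bar Z_kZ_j$, $\mathcal D_j=Z_j-ib_j$ and $\bar{\mathcal D}_j=\bar Z_j+i\bar b_j$. The Jacobi identities for \eqref{comm} read
\begin{equation}\label{jacobi}
\mathcal D_lL_{j\bar k}=\mathcal D_jL_{l\bar k},\qquad \bar{\mathcal D}_mL_{j\bar k}=\bar{\mathcal D}_kL_{j\bar m},\qquad TL_{j\bar k}=S_{j\bar k}v .
\end{equation}
By a \emph{frame derivative} of order $\nu$ we mean a composition of $\nu$ of the fields $Z_j,\bar Z_j,T$.

Since $Z_ju=c_j/2i$, one has
$$S_{j\bar k}u=\cos v\,L_{j\bar k},\qquad L_{j\bar k}=2\cos v\,D^2u(Z_j,\bar Z_k),\qquad \sigma=\cos v\,D^2u(T,T).$$
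The vectors $\de_{z_j}+c_j\de_w$ span the complex tangent space of the graph. In this basis the normalized Levi form is $L/\sqrt{1+|c|^2}$, and $g$ is the inverse of the Gram matrix. Equation \eqref{levi} is the case $\e=0$ of
\begin{equation}\label{reg}
g^{j\bar k}L_{j\bar k}+\e\sigma=f,\qquad f=nK\sqrt{1+|c|^2},\qquad 0\le\e\le1 .
\end{equation}

\begin{ex}
For $u=|z|^2$ we get $v=0$, $L_{j\bar k}=2\delta_{jk}$ and $Z_j=\de_{z_j}+i\bar z_j\de_t$. These fields generate the Heisenberg group.
\end{ex}

Using the square root of $g$, choose real vector fields $X_1,\dots,X_{2n}$ and $X_{2n+1}=\sqrt\e\,T$, with coefficients smooth in $Du$, such that for real $\varphi$
$$|\nabla\varphi|^2=2g^{j\bar k}Z_j\varphi\,\bar Z_k\varphi+\e(T\varphi)^2,\qquad \nabla\varphi:=(X_1\varphi,\dots,X_{2n+1}\varphi).$$
On complex or vector valued functions, $\nabla$ acts on the real components. With $a_\e=\sum X_\alpha\otimes X_\alpha$ and $F=f/\cos v$, equation \eqref{reg} becomes
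\begin{equation}\label{quasi}
a_\e(Du)\cdot D^2u=F(x,u,Du).
\end{equation}

\begin{defin}
A continuous function $u$ is a viscosity solution of \eqref{levi} if $a_0(D\varphi)\cdot D^2\varphi\ge F(x,\varphi,D\varphi)$ at every point where a $C^2$ function $\varphi$ touches $u$ from above, and the opposite inequality holds where $\varphi$ touches $u$ from below.
\end{defin}

We shall use the operators
$$\Lop=g^{j\bar k}S_{j\bar k}+\e T^2,\qquad V_{j\bar k}=i(b_j\bar Z_k-\bar b_kZ_j),\qquad V=g^{j\bar k}V_{j\bar k}.$$
The chain rule is $\Lop\Phi(\varphi)=\Phi'\Lop\varphi+\Phi''|\nabla\varphi|^2$. The field $V$ is real. We identify it with a vector of $\R^{2n+1}$, obtained by rotating the first $2n$ components of $\nabla v$, so that
\begin{equation}\label{V}
V\varphi=\langle V,\nabla\varphi\rangle,\qquad \langle V,\nabla v\rangle=0,\qquad |V|\le|\nabla v| .
\end{equation}
If $u$ solves \eqref{reg}, then
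\begin{equation}\label{Lw}
\Lop z=0,\qquad \Lop w=i\tau f,\qquad \Lop\varphi=a_\e\cdot D^2\varphi-f\sin v\,\varphi_t .
\end{equation}

Sections \ref{bound} and \ref{mais} are devoted to the following result.

\begin{teo}\label{compact}
Let $K>0$ be smooth. Let $u_i$ be smooth solutions of \eqref{reg} in $\Omega$, with parameters $0\le\e_i\to0$ and with $|u_i|+|Du_i|\le\Lambda$. Then $(u_i)$ is bounded in $C^\nu(\Omega')$ for every $\nu$ and every $\Omega'\Subset\Omega$.
\end{teo}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $u$ by $-u(z,-t)$ if necessary, we may assume $K>0$. We show that near any point $u$ is a uniform limit of smooth solutions of \eqref{reg} with $\e\to0$ and with bounded gradients. Theorem \ref{compact} then gives smoothness. Applied with $\e_i=0$, it also gives the estimate.

We work near the origin, where $u(0)=0$ and $u$ is $\Lambda$-Lipschitz. Modifying $K$ away from the origin, we may assume it is globally defined and bounded with all its derivatives. Let $\chi(p)$ be a cut-off function, equal to $1$ for $|p|\le\Lambda+3$ and to $0$ for $|p|\ge\Lambda+4$. Put $\hat a=\chi^2a_\e+(1-\chi)^2I$ and $\hat F=\chi F$. Let $u_\e$ be the mollification of $u$ at scale $\e$. On a small Euclidean ball $B_r$ consider the problem
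\begin{equation}\label{appr}
\hat a(DU)\cdot D^2U=\hat F(x,U,DU)+\vartheta(x)(U-u_\e),\qquad U=u_\e\ \text{ on }\de B_r .
\end{equation}
Here $\vartheta\ge0$ is smooth and independent of $\e$. It vanishes on $B_{r/4}$ and equals a large constant $\vartheta_0$ outside $B_{r/2}$. Since $\hat a\cdot D^2|z|^2\ge\gamma$, comparison with $\pm(2\Lambda r+C(r^2-|z|^2))$ gives the a priori bound $|U|\le Cr$. For $\e>0$ the equation is uniformly elliptic, and it is linear for large gradients. Hence it has a smooth solution \cite[Chapter 15]{GiT}.

\emph{Convergence.} Fix a small $R$, take $r\ll R$, and for $0<\mu\le1/2$ let
$$u^\mu(x)=(1+\mu)u\big(x/(1+\mu)\big)+\mu R .$$
Its graph is the image of the graph of $u$ under a homothety. This homothety preserves gradients, divides Hessians by $1+\mu$, and moves points by at most $C\mu R$. Since $F\geq\gamma$, for small $R$ the function $u^\mu$ is a viscosity supersolution of $a_0\cdot D^2\varphi=F-\gamma\mu$ in $B_{2r}$. Also $u^\mu\ge u+\mu R/2$ there.

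Fix $\mu_0>0$. The maximum over $\bar B_r\times\bar B_{2r}$ of
$$U(x)-u^\mu(y)-|x-y|^2/(2\sqrt\e)$$
is negative for $\mu=1/2$. If it is positive for $\mu=\mu_0$, it vanishes for some $\mu>\mu_0$, at a point $(x_0,y_0)$. Then $|x_0-y_0|$ and $|U(x_0)-u^\mu(y_0)|$ are $O(\sqrt\e)$. For small $\e$ we get $U(x_0)>u_\e(x_0)$, so $x_0$ is interior and $D^2U(x_0)\le\e^{-1/2}I$. A translate of $U$ touches $u^\mu$ from below at $y_0$, so $|DU(x_0)|\le\Lambda$. Comparing \eqref{appr} at $x_0$ with the viscosity inequality at $y_0$ gives $\gamma\mu_0\le C\sqrt\e$, which fails for small $\e$. Thus $U\le u^{\mu_0}$ for small $\e$. The same argument with $\mu<0$ gives a lower bound. Hence $U\to u$ uniformly as $\e\to0$.

\emph{A rough gradient bound.} For small $\e$ we have $|\Delta U|\le1$ wherever $|DU|\ge\Lambda+4$. As in \cite{IL}, for $x_0\in\bar B_{3r/4}$ consider
$$U(x)-U(y)-A_1\big(|x-y|-|x-y|^{3/2}\big)-A_2\big(|x-x_0|^2+|y-x_0|^2\big).$$
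For $A_2=A_2(r)$ large, a positive maximum is interior. For $A_1=A_1(r)$ large, both gradients exceed $\Lambda+4$ there, and the second order conditions give $\Delta U(x)-\Delta U(y)\le-A_1+CA_2<-2$. This is impossible, so $|DU|\le A_1$ on $\bar B_{3r/4}$. The constant $A_1$ does not depend on $\vartheta_0$.

\emph{Removing the truncation.} Take a smooth $\zeta\ge0$ that vanishes on $B_{r/2}$ and exceeds $A_1^2+1$ on $\de B_{3r/4}$. If $Ar\le1$, the function $|DU|^2+A|z|^2-\zeta$ has an interior maximum in $B_{3r/4}$. Suppose $|DU|\ge\Lambda+1$ at this point. We have $\hat a=\Sigma\Sigma^t$ with $\Sigma(p)$ Lipschitz uniformly in $\e$, so $|\hat a_p\cdot D^2U|\le C|D^2U\,\Sigma|$. Differentiating \eqref{appr} and absorbing this term in $|D^2U\,\Sigma|^2$, we get
$$\hat a\cdot D^2|DU|^2\ge-C\big(1+\big|D|DU|^2\big|^2\big)+2\vartheta-o(1)\qquad(\e\to0).$$
At the maximum this yields
$$0\ge\gamma A-C(1+|D\zeta|^2+|D^2\zeta|)+2\vartheta-o(1),$$
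with $C$ independent of $A,r,\vartheta_0$. Choosing first $A$, then $r$, and then $\vartheta_0$, we reach a contradiction. Therefore $|DU|\le\Lambda+2$ in $B_{r/2}$, and $U$ solves \eqref{reg} in $B_{r/4}$.
\end{proof}

\section{The bound for the Levi form}\label{bound}

Let $(u_i)$ be as in Theorem \ref{compact}. We work near the origin and assume that $u_i\to u$ uniformly, with $u(0)=0$. We often drop the index $i$, and no constant depends on it. Put
$$P=|\nabla v|,\qquad Y=1+|\nabla c| .$$
Since $Du$ is a smooth function of $(c,v)$, the formulas of Section \ref{defprel} give
\begin{equation}\label{sizes}
|L|+\sqrt\e\,|b|\le CY,\qquad \e|\sigma|\le C(1+|L|),\qquad |\nabla Du|\le C(Y+P).
\end{equation}

Let $\de$ be a coordinate derivative and $\varphi=\de u$. Then $\de c_j=2iZ_j\varphi/(1-iu_t)$. Differentiate \eqref{quasi}, written as
$$2g^{j\bar k}D^2u(Z_j,\bar Z_k)+\e\cos^2v\,u_{tt}=f/\cos v .$$
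The derivative of $1/\cos v$ produces the last term in \eqref{Lw}. Each remaining term is bounded, or is $O(\e u_{tt}\varphi_t)$, or contains $\de c$ or $\de\bar c$ multiplied by $O(1+|L|+|Zu_t|)$. Hence there is a real vector field $\mathcal B$, the same for all $\de$, such that
\begin{equation}\label{lin}
(\Lop-\mathcal B)Du=O(1),\qquad |\mathcal B\psi|\le C(1+|\nabla Du|)|\nabla\psi|\quad\text{for all }\psi .
\end{equation}
Applying $\Lop-\mathcal B$ to $(1-iu_t)c_j=2iu_{z_j}$, and $T$ to \eqref{reg}, we obtain
\begin{equation}\label{Lcv}
\Lop c=O\big(Y(Y+P)\big),\qquad \Lop v=Tf-(Tg^{j\bar k})L_{j\bar k}=O\big(Y(Y+P)\big).
\end{equation}

\begin{lem}\label{cont}
There is $c^0\in\CC^n$ with the following property. For every $\delta>0$ there is a ball around the origin on which $|c-c^0|\le\delta$ for all large $i$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the compact set of all limits of $Du_i(x_i)$ along subsequences with $x_i\to0$. We must show that the function $c=c(p)$ defined in \eqref{fields} is constant on $\mathcal K$. Call $p\in\mathcal K$ \emph{exposed} if it is the unique farthest point of $\mathcal K$ from some point $q$. We claim that for such $p$
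\begin{equation}\label{plane}
u\big(z,\re (c(p)\cdot z)\big)=\im (c(p)\cdot z)+o(|z|).
\end{equation}

By \eqref{lin}, $\varphi=|Du_i-q|^2$ satisfies $\Lop\varphi\ge-C|\nabla\varphi|^2-C$. Thus, for a suitable $A_0$, the function $\Phi(p')=\exp(A_0|p'-q|^2)$ satisfies $\Lop\,\Phi(Du_i)\ge-C$. This is the classical device of Ladyzhenskaya and Ural'tseva (see \cite[Chapter 13]{GiT}).

Put $\omega=w-c(p)\cdot z$, and suppose \eqref{plane} fails. By the Lipschitz bound there are $\delta\in(0,1)$ and points $z^*$, with $r=|z^*|$ arbitrarily small, such that $|\omega|\ge\delta r$ whenever $|z-z^*|\le\delta r$ and $i$ is large. For $A$ large, the function
$$\beta=\exp(-A|z-z^*|^2/r^2)-e^{-4A}$$
satisfies $\Lop\beta\ge\gamma r^{-2}$ for $\delta r\le|z-z^*|\le2r$. Its value $\beta(0)>0$ does not depend on $r$. Consider
$$\Psi=\beta-\frac{|\omega|^2}{\delta^2r^2}+A'\big(\Phi(Du_i)-\Phi(p)\big)\quad\text{on}\quad \{|z-z^*|\le2r,\ |\omega|\le\delta r\}.$$
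Let $r\to0$. For each $r$ take $i$ so large that $u_i-u=o(r)$ and that $Du_i=p+o(1)$ at some point $x=o(r)$. Then $\max\Psi\ge\beta(0)-o(1)$, while $\Psi\le o(1)$ on the boundary, by the definition of $\mathcal K$.

So $\Psi$ has a positive interior maximum. There $|z-z^*|>\delta r$ and $\Phi(Du_i)\ge\Phi(p)-1/A'$. Since $p$ is the only maximum point of $\Phi$ on $\mathcal K$, the quantity $|c-c(p)|$ is as small as we wish at this point, provided $A'$ is large and then $r$ is small. By \eqref{Lw},
$$r^2\Lop\Psi\ge\gamma-C\delta^{-2}\big(|c-c(p)|^2+\e_i+r\big)-CA'r^2>0 .$$
This contradiction proves \eqref{plane}.

If two exposed points had $c(p)\ne c(p')$, we could choose $z\to0$ along a ray on which $(c(p)-c(p'))\cdot z$ is purely imaginary and nonzero. This would contradict \eqref{plane}. Hence all exposed points lie in one level set $\{p:c(p)=c^0\}$, which is an affine line by \eqref{fields}. Finally, $\mathcal K$ lies in the closed convex hull of its exposed points. Indeed, a farthest point $p$ from a very distant $q$ almost maximizes any prescribed linear function, and it is the unique farthest point from $2q-p$.
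\end{proof}

We next derive equations for $\sigma$ and $L$. From \eqref{comm} and \eqref{commv},
$$[T,S_{j\bar k}]=\big(2V_{j\bar k}+2b_j\bar b_k-\sigma L_{j\bar k}\big)T .$$
By \eqref{jacobi}, it follows that
\begin{equation}\label{TTL}
T^2L_{j\bar k}=(S_{j\bar k}+2V_{j\bar k}+2b_j\bar b_k)\sigma-\sigma^2L_{j\bar k}.
\end{equation}
Applying $T^2$ to \eqref{reg} therefore gives
\begin{equation}\label{eqsigma}
(\Lop+2V+P^2)\sigma=f\sigma^2+T^2f-2(Tg^{j\bar k})TL_{j\bar k}-(T^2g^{j\bar k})L_{j\bar k}.
\end{equation}

Put $H_{j\bar k}=S_{j\bar k}-2V_{j\bar k}+2b_j\bar b_k$. Then
$$\mathcal D_j\bar{\mathcal D}_k+\bar{\mathcal D}_k\mathcal D_j=H_{j\bar k}+\sigma L_{j\bar k},\qquad [\mathcal D_j,\bar{\mathcal D}_k]\varphi=i(\varphi\,TL_{j\bar k}-L_{j\bar k}T\varphi).$$
Using \eqref{jacobi} twice in each line,
\begin{align*}
\bar{\mathcal D}_m\mathcal D_lL_{j\bar k}&=\mathcal D_j\bar{\mathcal D}_kL_{l\bar m}-[\mathcal D_j,\bar{\mathcal D}_m]L_{l\bar k},\\
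\mathcal D_l\bar{\mathcal D}_mL_{j\bar k}&=\bar{\mathcal D}_k\mathcal D_jL_{l\bar m}+[\mathcal D_l,\bar{\mathcal D}_k]L_{j\bar m}.
\end{align*}
Adding these lines, and rewriting \eqref{TTL}, we get
\begin{align*}
H_{l\bar m}L_{j\bar k}&=H_{j\bar k}L_{l\bar m}+2i(L_{j\bar m}TL_{l\bar k}-L_{l\bar k}TL_{j\bar m}),\\
H_{l\bar m}\sigma&=(T^2+\sigma^2)L_{l\bar m}-4V_{l\bar m}\sigma .
\end{align*}
Now apply $H_{l\bar m}$ to \eqref{reg}. Let $G$ be the matrix $G_{kj}=g^{j\bar k}$ and let $s=\e\sigma$. Since
$$S_{l\bar m}c_j=2Z_l(i\tau L_{j\bar m})+iL_{l\bar m}Tc_j=O(|\nabla L|+|L|P),$$
we have $S_{l\bar m}g,\ S_{l\bar m}f=O(Y^2+YP+|\nabla L|)$. The result is
\begin{multline}\label{eqL}
(\Lop-2V+P^2)L+2i\big((TL)GL-LG(TL)\big)\\
=O\big(P^2+P|\nabla s|+Y|\nabla L|+(1+|L|)Y(Y+P)\big).
\end{multline}

\begin{lem}\label{Lbound}
There is a ball around the origin on which $|L|\le C$ for all large $i$.
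\end{lem}

\begin{proof}
Let $W=G^{1/2}LG^{1/2}$ and $W'=G^{1/2}(TL)G^{1/2}$, and put
$$E=P^2+Y(|\nabla W|+|\nabla s|)+(1+|W|)Y(Y+P).$$
By \eqref{eqL} and \eqref{Lcv},
\begin{equation}\label{sysW}
(\Lop-2V+P^2)W=2i[W,W']+O(P|\nabla s|+E).
\end{equation}
By \eqref{commv}, $T^2g$ and $T^2f$ are $O(1+|b|^2+|\sigma|+|b||\sigma|+|Z\sigma|)$. Multiplying \eqref{eqsigma} by $\e$ and using \eqref{sizes}, we find
\begin{equation}\label{syss}
(\Lop+2V+P^2)s=O(E).
\end{equation}
The commutator in \eqref{sysW} is not controlled by $\nabla W$. However, it is orthogonal to $W$ for the trace inner product, so it drops out of all the computations below.

Choose $\lambda>1$ such that $\lambda\arctan\Lambda<\pi/2$. Put $\psi=\cos\lambda v\geq\gamma$ and $a=\lambda\tan\lambda v$. (Such weights go back to the theory of conjugate functions, cf.\ \cite{HS}.) Suppose a vector valued function $y$ satisfies $(\Lop\pm2V+P^2)y=\mathcal R$. Let $q\ge4$ be even and let $\xi=\nabla\log|y|$. Where $y\neq0$, the chain rule gives
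\begin{multline*}
\frac{\Lop(\psi^{-q}|y|^q)}{q\,\psi^{-q}|y|^q}\ge(q-1)|\xi|^2+2\langle\xi,qa\nabla v\mp V\rangle\\
+\big((q+1)a^2+\lambda^2-1\big)P^2+a\Lop v+\frac{y\cdot\mathcal R}{|y|^2}.
\end{multline*}
By \eqref{V}, $|qa\nabla v\mp V|^2\le(q^2a^2+1)P^2$. Minimizing in $\xi$, we see that the first three terms add up to at least
$$\Big(\lambda^2-1-\frac{1+a^2}{q-1}\Big)P^2\ge\gamma P^2,$$
once $q$ is fixed large enough. Without the weight we have instead
$$\Lop|y|^q\ge\tfrac q2|y|^{q-2}|\nabla y|^2-C|y|^qP^2+q|y|^{q-2}\,y\cdot\mathcal R .$$
The last inequality also holds when the components of $y$ carry different signs in front of $V$.

Now take $y=(W,\Gamma s)$ with $\Gamma\ge1$, and put
$$Q=\psi^{-q}\big(|W|^q+|\Gamma s|^q\big)+\mu|y|^q .$$
For a small $\mu>0$, and with constants independent of $\Gamma$, we obtain
$$\Lop Q\ge\gamma\big(|y|^qP^2+|y|^{q-2}|\nabla y|^2\big)-C|y|^{q-1}\big(\Gamma^{-1}P|\nabla y|+\Gamma E\big)-C|y|^q|\Lop v| .$$
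Fix $\Gamma$ large to absorb the term $P|\nabla y|$. By \eqref{Lcv} and Young's inequality, there is $C_1$ such that
$$\Lop Q\ge\gamma QP^2-CQY^2\qquad\text{wherever }|y|\ge C_1 .$$

Let $\eta$ be a smooth cut-off function supported in a ball where $|c-c^0|\le\delta$. By \eqref{Lw}, $\nabla\eta$ and $\Lop\eta$ are bounded. By \eqref{Lcv},
$$\Lop|c-c^0|^2\ge2|\nabla c|^2-C\delta Y(Y+P).$$
Consider a maximum point of $\eta^qe^{A|c-c^0|^2}Q$ at which $|y|\ge C_1$. There $|\nabla\log Q|\le CA\delta Y+C_\eta/\eta$, and hence
$$0\ge\gamma P^2+(A-C)Y^2-2A-CA\delta Y(Y+P)-CA^2\delta^2Y^2-C_\eta\eta^{-2}.$$
Choose $A$ large and then $\delta$ small; Lemma \ref{cont} provides the corresponding ball. We conclude that $\eta Y\le C$ at the maximum point. Since $|y|\le CY$, the function $\eta^qQ$ is bounded.
\end{proof}

\section{The main Lemma}\label{mais}

The blow-up limits will be systems of vector fields on $\CC^n\times\R$ of the form
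\begin{equation}\label{normal}
Z_j=\de_{z_j}+\alpha_j(z,y)\de_y,\qquad T=\de_y,
\end{equation}
together with a real function $v$ and a Hermitian matrix $L$ for which \eqref{comm} holds, with $b_j=Z_jv$. Again we put $\sigma=Tv$. The identities \eqref{commv}, \eqref{jacobi} and \eqref{TTL} depend only on \eqref{comm}. We define $\Lop,\nabla,V$ as before, with $g^{j\bar k}=\delta_{jk}$.

\begin{lem}\label{liouville}
Consider a smooth system as above. Suppose that $\sup|v|<\pi/2$, and that $v$, $L$ and each of their frame derivatives are bounded. Suppose that
$$\tr L+\e\sigma=f$$
for constants $\e,f\ge0$, and that either $f>0$ or $\sigma\equiv0$. Then $v$ and $L$ are constant.
\end{lem}

\begin{proof}
By \eqref{jacobi}, $\Lop v=0$. If $\sigma\equiv0$, then $v$ is a bounded harmonic function of $z$, hence constant. If $v$ is constant, \eqref{jacobi} gives $L=L(z)$ and $\de_j\bar\de_jL_{l\bar m}=\de_l\bar\de_m\tr L=0$, so $L$ is constant too.

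Assume then that $f>0$ and that $v$ is not constant. Subtracting a constant from $v$, we may suppose
$$\sup v=-\inf v=\theta\in(0,\pi/2).$$
We write $d(v)=\theta-|v|$. Equation \eqref{eqsigma} and the identity $\Lop v=0$ give
\begin{equation}\label{model}
(\Lop+2V+|\nabla v|^2)\sigma=f\sigma^2,\qquad (\Lop+2V+|\nabla v|^2)\cos v=0 .
\end{equation}
We also need an equation for $b$. By \eqref{comm} and \eqref{jacobi},
$$[Z_l,\Lop]v=-2iL_{l\bar j}Tb_j-i\sigma\mathcal D_l(\tr L)-\e(2ib_lT\sigma+i\sigma Tb_l).$$
Since $\mathcal D_l(\tr L)=-ifb_l-\e(Tb_l-2i\sigma b_l)$, it follows that
\begin{equation}\label{eqb}
\Lop b_l=2iL_{l\bar j}Tb_j+(f\sigma-2\e\sigma^2+2i\e T\sigma)b_l .
\end{equation}

Give $\CC^n\times\R$ the metric for which $\re Z_j,\im Z_j,T$ are orthonormal. By \eqref{comm}, $\de_y\alpha_j=ib_j$ is bounded, so this metric is complete. Its connection coefficients and its curvature are bounded. By Omori's maximum principle \cite{O}, every smooth function $\varphi$ that is bounded above has a maximizing sequence along which $\nabla\varphi\to0$ and $\limsup\Lop\varphi\le0$.

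\medskip
\emph{Step 1: $\sigma\le0$.} By \eqref{model}, $\varphi=\sigma/\cos v$ satisfies $\Lop\varphi\ge f\cos\theta\,\varphi^2-C|\nabla\varphi|$. Hence $\sup\varphi\le0$.

\medskip
\emph{Step 2: an inequality of Li--Yau type} (cf.\ \cite{LY}). We claim that
\begin{equation}\label{LY}
|\nabla v|^2\le C\,d(v)^{1/2}\,|\sigma| .
\end{equation}
Let $\lambda>1$ be slightly smaller than $\pi/(2\theta)$, and put $\psi=\cos\lambda v$. Fix $\beta\in[1/2,1)$ such that $\beta\lambda^2\ge1+\gamma$ for all such $\lambda$. For $A\ge1$ and $\delta>0$ put
$$\phi(v)=A\psi^\beta,\qquad a=\phi'/\phi,\qquad s=\delta\cos v-\sigma .$$
Then, uniformly in $\lambda$,
$$-\Big(1+\frac{\phi''}{\phi}\Big)=\beta\lambda^2-1+\beta(1-\beta)\lambda^2\tan^2\lambda v\ge\frac{\gamma}{\psi^{2}},\qquad |a|\le\frac C\psi .$$
The function $|b|^2/(s\phi)$ is bounded. Suppose its supremum exceeds $1$, and evaluate everything along an Omori sequence. There $|b|^2\ge s\phi$, so $|\nabla v|$ is bounded away from zero. Moreover, with $\xi=\nabla\log s$,
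$$\nabla\log|b|^2=\xi+a\nabla v+o(1).$$
In \eqref{eqb} the term containing $T\sigma$ does not contribute to $\re(\bar b_l\Lop b_l)$. Using also \eqref{commv} and \eqref{model}, we get
\begin{align*}
\Lop\log|b|^2&\ge-\tfrac12\big|\nabla\log|b|^2\big|^2-C\big(|\nabla\sigma|/|b|+|\sigma|\big),\\
-\Lop\log s&\ge|\xi|^2+2\langle V,\xi\rangle+|\nabla v|^2,\\
-\Lop\log\phi&=(a^2-\phi''/\phi)|\nabla v|^2 .
\end{align*}
Add these three lines and put $\xi'=\xi-a\nabla v+2V$. By \eqref{V},
$$\Lop\log\frac{|b|^2}{s\phi}\ge\frac12|\xi'|^2+\gamma\frac{|\nabla v|^2}{\psi^2}-C\Big(\frac{|\nabla\sigma|}{|b|}+|\sigma|\Big)-o(1).$$
By Step 1, $|\sigma|\le s$ and $\delta\le Cs$. Hence $|\nabla\sigma|\le Cs(|\xi'|+|\nabla v|/\psi)$. Since $s\le|b|^2/(A\psi)$,
$$\frac{|\nabla\sigma|}{|b|}+|\sigma|\le\frac CA\,\frac{|\nabla v|}{\psi}\Big(|\xi'|+\frac{|\nabla v|}{\psi}\Big).$$
For a large $A$, independent of $\delta$ and $\lambda$, this contradicts Omori's principle. Thus $|b|^2\le s\phi$ everywhere. Letting $\delta\to0$ and $\lambda\to\pi/(2\theta)$, we get $|b|^2\le Cd(v)^{1/2}|\sigma|$. Finally, on each line $\{z\}\times\R$ the functions $\theta\pm v$ are nonnegative and have bounded second derivative. So $\sigma^2\le Cd(v)$, and \eqref{LY} follows.

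\medskip
\emph{Step 3: integration along the lines $\{z\}\times\R$.} On each such line $\sigma$ is integrable and Lipschitz, so it tends to $0$ at both ends. By \eqref{LY}, so does $b$. The horizontal lifts of a segment in $\CC^n$ define increasing homeomorphisms between the lines above its points. Integrating $b$ along these lifts and using dominated convergence, we see that the limits of $v$ as $y\to\pm\infty$ do not depend on $z$. Thus $v$ decreases from $\theta$ to $-\theta$ on every line, and by monotonicity the limits are locally uniform in $z$.

Let $\psi$ now be any function in $C_c^\infty(-\theta,\theta)$. Then $\psi(v)$ has compact support in $y$, locally uniformly in $z$, and
$$\int\psi(v)|\sigma|\,dy=\int\psi .$$
For any $\varphi$ with such a support we have
$$\de_{z_j}\int\varphi\,dy=\int(Z_j+ib_j)\varphi\,dy,\qquad \int T\varphi\,dy=0 .$$
Write $\Delta=2\de_{z_j}\de_{\bar z_j}$. Using \eqref{commv}, $Vv=0$, $\Lop v=0$ and $\tr L=f-\e\sigma$, we obtain
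\begin{align}
\Delta\int\psi(v)\,dy&=\int(\psi''+\psi)(v)\,|\nabla v|^2\,dy+f\int\psi,\label{id1}\\
-2\im\,\de_{\bar z_j}\int\psi(v)\,b_j\,dy&=\int\psi(v)\,|\nabla v|^2\,dy+f\int\psi .\label{id2}
\end{align}

For every smooth function $h$ on $\CC^n$, the mean of $h$ over $\{|z|<R\}$ equals $h(0)+\gamma_nR^2\int\Delta h\,d\pi_R$. Here $\gamma_n>0$, and $\pi_R$ is a probability measure with density at least $\gamma R^{-2n}$ on $\{|z|<R/2\}$. Define measures on $(-\theta,\theta)$ by
\begin{align*}
e_R(\psi)&=\iint\psi(v)|\nabla v|^2\,dy\,d\pi_R,\\
\mu_R(\psi)&=\frac{1}{R^2\,|\{|z|<R\}|}\int_{|z|<R}\int\psi(v)\,dy\,dz .
\end{align*}
By \eqref{LY}, $e_R$ has density at most $Cd^{1/2}$. Along a sequence $R\to\infty$ these densities converge weakly to a function $e$ with $0\le e\le Cd^{1/2}$. By \eqref{id1}, $\mu_R$ converges to the nonnegative measure
$$\mu=\gamma_n(e''+e+f).$$
Thus $e''\ge-C$. Since $e$ tends to zero at $\pm\theta$, comparison with a parabola improves its decay to
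\begin{equation}\label{decay}
e\le Cd .
\end{equation}
Test $\mu$ with cut-off functions that equal $1$ on $\{d\ge\delta\}$ and have second derivative $O(\delta^{-2})$. By \eqref{decay}, $\mu$ has finite total mass.

Now let $\psi\ge0$, and choose $0\le\chi\le1$ in $C_c(-\theta,\theta)$ equal to $1$ on the support of $\psi$. Integrate \eqref{id2} against a cut-off function of $z$ supported in $\{|z|<R/2\}$. By the Cauchy--Schwarz inequality,
$$f\int\psi\le\frac C{R^{2n+1}}\int_{|z|<R/2}\int\psi(v)|b|\,dy\,dz\le C\,e_R(\psi^2)^{1/2}\mu_R(\chi)^{1/2}.$$
Letting $R\to\infty$ and using \eqref{decay}, we get
$$\Big(\int\psi\Big)^2\le C\int\psi^2\,d,$$
with $C$ independent of $\psi$. By approximation we may take $\psi=1/d$ on $\{d>\delta\}$ and $\psi=0$ elsewhere. This gives $\log(\theta/\delta)\le C$ for every $\delta>0$, which is absurd.
\end{proof}

To produce the blow-up limits we need two auxiliary results. In both of them we allow, in \eqref{reg}, general coefficients $g(z,w,c)$ and $f(z,w,c)$. The first is a subelliptic bootstrap of a standard kind (cf.\ \cite{X}). We include the proof because we need uniformity in $\e$.

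\begin{lem}\label{higher}
Let $u$ be a smooth solution of \eqref{reg} in a ball, with $\|u\|_{C^{2n+8}}\le C$. Suppose that, along the graph of $(w,c)$, the coefficients $g,f$ and each of their derivatives are bounded, $g\ge\gamma I$, and $f+\e\ge\gamma$. Then each derivative of $u$ is bounded on smaller balls, in terms of these data only.
\end{lem}

\begin{proof}
We show by induction that $D^\nu u$ and $\nabla D^\nu u$ are bounded in $L^2_{\rm loc}$. This is clear for $\nu\le2n+7$. Let $\nu\ge2n+8$, and assume it for smaller orders. By Sobolev's inequality, the derivatives of $u$ of order at most $\nu/2+2$ are locally bounded.

Let $\varphi$ be a derivative of $u$ of order $\nu$. Differentiating \eqref{quasi} and using $a_\e=\sum X_\alpha\otimes X_\alpha$, we obtain
$$a_\e\cdot D^2\varphi=\mathcal B'\cdot D\varphi+O\Big(|\nabla D^\nu u|+1+\sum_{j\le\nu}|D^ju|\Big),$$
where $\mathcal B'$ is real and bounded in $C^1$. Multiply by $\eta^4\varphi$, with $\eta$ a cut-off function, integrate by parts, and sum over $\varphi$. This gives
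\begin{equation}\label{cacc}
\int\eta^4|\nabla D^\nu u|^2\le C\int\eta^2|D^\nu u|^2+C .
\end{equation}
Next let $\varphi$ be a derivative of order $\nu-1$. By \eqref{comm} and \eqref{reg},
$$(f+\e)(T\varphi)^2=\big(ig^{j\bar k}[Z_j,\bar Z_k]\varphi\big)T\varphi+O(|\nabla\varphi|^2).$$
Multiply by $\eta^2$ and integrate by parts once in each term of the commutator. Since $|D\varphi|\le C(|\nabla\varphi|+|T\varphi|)$, the inductive hypothesis yields
$$\int\eta^2|D^\nu u|^2\le\delta\int\eta^4|\nabla D^\nu u|^2+C_\delta$$
for every $\delta>0$. Together with \eqref{cacc}, this closes the induction.
\end{proof}

Given a point of the graph, we translate it to $z=0$. We lift the rays of $\CC^n$ horizontally from this point, and then flow along $T$ for a time $y$. This defines \emph{normal coordinates} $(z,y)$, in which the fields have the form \eqref{normal}. From now on $\ell=2n+9$.

\begin{lem}\label{coord}
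Suppose that $|v|\le\arctan\Lambda$. Let $\nu\ge2$, and suppose that $L$ and the frame derivatives of $v$ and $L$ of order at most $\nu$ are bounded on $\{|z|,|y|\le R\}$, where $R\geq1$. Then, with bounds that do not involve $c$:
\begin{itemize}
\item[(i)] $\alpha$, $v$ and $L$ are bounded in $C^{\nu-1}$ in the normal coordinates;
\item[(ii)] there is a holomorphic function $\mathcal F(z)$ on $\{|z|<1\}$ such that $w-\mathcal F(z)$ vanishes at the origin and is bounded in $C^{\nu-1}(\{|z|,|y|\le3/4\})$.
\end{itemize}
\end{lem}

\begin{proof}
In real notation $z=\mathrm x\in\R^{2n}$, the horizontal fields are $N_a=\de_a+\alpha_a\de_y$. They satisfy $[N_a,T]=\beta_aT$ and $[N_a,N_b]=\omega_{ab}T$, where $\beta$ is linear in $b$ and $\omega$ is linear in $L$. Thus $\de_y\alpha_a=-\beta_a$. On $\{y=0\}$ we have $\mathrm x_a\alpha_a=0$, and therefore
$$\frac{d}{d\rho}\big(\rho\,\alpha_b(\rho\mathrm x)\big)=\rho\,\mathrm x_a\omega_{ab}(\rho\mathrm x)-\mathrm x_a\beta_a(\rho\mathrm x)\,\rho\,\alpha_b(\rho\mathrm x).$$
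These linear equations bound the $C^j$ norm of $\alpha$ by those of $b$ and $L$. Conversely, since $\de_a=N_a-\alpha_aT$, the $C^{j+1}$ norm of a function is bounded by its frame derivatives of order at most $j+1$ and the $C^j$ norm of $\alpha$. Induction on $j$ gives (i).

Let $w_0(z)=w(z,0)$. Since $\bar Z_jw=0$, the form $\bar\de w_0=-\tau\bar\alpha_j\,d\bar z_j$ is bounded in $C^{\nu-1}$. Let $\mathcal F$ be the Bergman projection of $w_0$ on the unit ball. By H\"ormander's estimate \cite{H}, $w_0-\mathcal F$ is bounded in $L^2$. By interior elliptic estimates, it is bounded in $C^{\nu-1}(\{|z|\le3/4\})$. Adjusting $\mathcal F$ by a constant and using $\de_yw=\tau$, we get (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
It suffices to prove the following: if $u_i\to u$ uniformly, then $(u_i)$ is bounded in every $C^\nu$ near any given point. We take this point as the origin, with $u(0)=0$. Lemmas \ref{cont} and \ref{Lbound} then apply.

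For $0<r\le1$ put
$$h=r(r+\sqrt\e),\qquad \kappa=\frac{r}{r+\sqrt\e}.$$
Rescale around a point $(z^0,w^0)$ of the graph by
$$z'=(z-z^0)/r,\qquad w'=(w-w^0)/h .$$
Then $Z_j'=rZ_j$, $T'=hT$, $v'=v$ and $L'=\kappa L$. The equation becomes
\begin{equation}\label{scaled}
g^{j\bar k}L'_{j\bar k}+(1-\kappa)^2\sigma'=\kappa f .
\end{equation}
Let $\rho_i(x)$ be the largest $r\le1$ such that all rescaled frame derivatives of $v'$ and $L'$, of orders $1$ to $\ell$, have modulus at most $1$ at $x$. These moduli are increasing in $r$, and $\rho_i$ is positive and continuous. A normal box $\{|z'|,|y'|\le R\}$ lies in a Euclidean ball of radius $CRr$ in the original variables.

\emph{Higher derivatives.} Suppose $\rho_i\ge r/2$ on the unit normal box around a point near the origin. Then Lemma \ref{coord} applies with $\nu=\ell$. Put $\tilde w=w'-\mathcal F(z')$. This holomorphic change of variables preserves $Z'_j,T',v',L'$. Since $\de_{y'}\re\tilde w=\cos v\ge\gamma$, the hypersurface is now the graph of a function $\tilde u$ that is bounded in $C^{\ell-1}$ on a ball of fixed radius.

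The old variables are given in terms of the new ones by
$$z=z^0+rz',\qquad w=w^0+h\big(\mathcal F(z')+\tilde w\big),\qquad c=\frac hr\big(\de\mathcal F(z')+\tilde c\big).$$
Here $c$, $\tilde c=Z'\tilde w$ and $h/r$ are bounded. So the holomorphic function $(h/r)\de\mathcal F$ is bounded. By Cauchy's estimates, it and $h\mathcal F$ are bounded with all their derivatives on $\{|z'|\le1/2\}$. Therefore the coefficients of \eqref{scaled} satisfy the hypotheses of Lemma \ref{higher}; note that $\kappa f+(1-\kappa)^2\ge\gamma$. We conclude that the rescaled frame derivatives of $v'$ and $L'$ \emph{of every order} are bounded at the centre of the box.

\emph{Blow-up.} We claim that $\rho_i$ is bounded below near the origin, uniformly for large $i$. Otherwise, along a subsequence, there are points $\bar x_i\to0$ with $\rho_i(\bar x_i)\to0$. Let $x_i$ maximize
$$\frac{\rho_i(\bar x_i)^{1/2}-|x-\bar x_i|}{\rho_i(x)},$$
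and put $r_i=\rho_i(x_i)$. Then $x_i\to0$ and $r_i\to0$. Moreover $\rho_i\ge r_i/2$ on the Euclidean ball of centre $x_i$ and radius $R_ir_i$, for some $R_i\to\infty$.

Rescale at $x_i$ with $r=r_i$. By the previous paragraph, each frame derivative of $v'$ and $L'$ is bounded on every normal box for large $i$, with a bound independent of the box. By Lemma \ref{coord}(i), a subsequence converges smoothly to a system of the form \eqref{normal} on $\CC^n\times\R$. We may also assume $\kappa\to\kappa_\infty$.

By Lemma \ref{cont}, $g$ and $f$ converge locally uniformly to constants, and the limit of $f$ is positive. After a linear change of $z$, the limit of $g$ is the identity. By Lemma \ref{Lbound}, $|L'|\le C\kappa$. If $\kappa_\infty=0$, the limit therefore has $L=0$, and $\sigma=0$ by \eqref{scaled}. In either case Lemma \ref{liouville} shows that the limits of $v'$ and $L'$ are constant. But $r_i=\rho_i(x_i)<1$, so one of their finitely many frame derivatives of orders $1$ to $\ell$ has modulus $1$ at the centre. This contradiction proves the claim.

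Finally, rescale at the origin with a fixed small $r$, so that $h\ge r^2$. As shown above, $w=w^0+h(\mathcal F+\tilde w)$ is bounded in $C^{\ell-1}$ on a fixed normal box, and $\de_{y'}t\ge\gamma h$. Hence $u_i$ is bounded in $C^{\ell-1}$ on a fixed ball. Lemma \ref{higher} bounds all its derivatives on a smaller ball.
\end{proof}

\section{Examples and further comments}\label{excom}

The hypothesis that $K$ does not vanish cannot be dropped.

\begin{ex}
A smooth function $u=u(t)$ has $c=0$ and $L=0$. By uniform approximation, every Lipschitz function of $t$ is a viscosity solution of \eqref{levi} with $K=0$. Likewise, if $\e=f=0$, then any bounded function $v=v(y)$ solves the equation in Lemma \ref{liouville} with $L=0$.
\end{ex}

The hypothesis $K\neq0$ enters three times. It gives the comparison by homotheties in Section \ref{defprel}. It makes $T$ a combination of commutators in Lemma \ref{higher}. And it provides the terms $f\sigma^2$ in \eqref{model} and $f\int\psi$ in \eqref{id2}.

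\begin{ex}
If $u=u(\re z)$, equation \eqref{levi} becomes
$$\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=2nK .$$
So Theorem \ref{main} contains the classical smoothness of Lipschitz graphs in $\R^{n+1}$ with smooth nonvanishing mean curvature.
\end{ex}

For $n\ge2$, the mean of the Levi eigenvalues cannot be replaced by their product, because of the examples in \cite{GLM}.

We finally return to the linear theory. Along any Lipschitz solution, the fields $\re Z_j,\im Z_j$ and the matrix $g$ are smooth by Theorem \ref{main}. The identity
$$ig^{j\bar k}[Z_j,\bar Z_k]=nK\sqrt{1+|c|^2}\;T$$
shows that these fields satisfy H\"ormander's condition at step two. Hence the invariant Harnack inequality of \cite{BBLU} holds locally for the non-divergence operator in \eqref{levi}. No assumption on the eigenvalues of its matrix is needed.

\begin{thebibliography}{BBLU}

\bibitem[AGT]{AGT} F. Abedin, C. E. Guti\'errez, G. Tralli, \emph{Harnack's inequality for a class of non-divergent equations in the Heisenberg group}, arXiv:1705.10856.

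\bibitem[BG]{BG} E. Bedford, B. Gaveau, \emph{Hypersurfaces with bounded Levi form}, Indiana Univ. Math. J. 27 (1978), 867--873.

\bibitem[BBLU]{BBLU} M. Bramanti, L. Brandolini, E. Lanconelli, F. Uguzzoni, \emph{Non-divergence equations structured on H\"ormander vector fields: heat kernels and Harnack inequalities}, Mem. Amer. Math. Soc. 204 (2010), no. 961.

\bibitem[C]{C} G. Citti, \emph{$C^\infty$ regularity of solutions of the Levi equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998), 517--534.

\bibitem[CLM]{CLM} G. Citti, E. Lanconelli, A. Montanari, \emph{Smoothness of Lipschitz-continuous graphs with nonvanishing Levi curvature}, Acta Math. 188 (2002), 87--128.

\bibitem[CM]{CM} G. Citti, A. Montanari, \emph{$C^\infty$ regularity of solutions of an equation of Levi's type in $\R^{2n+1}$}, Ann. Mat. Pura Appl. 180 (2001), 27--58.

\bibitem[FGL]{FGL} G. Di Fazio, C. E. Guti\'errez, E. Lanconelli, \emph{Covering theorems, inequalities on metric spaces and applications to PDE's}, Math. Ann. 341 (2008), 255--291.

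\bibitem[GiT]{GiT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[GLM]{GLM} C. E. Guti\'errez, E. Lanconelli, A. Montanari, \emph{Nonsmooth hypersurfaces with smooth Levi curvature}, Nonlinear Anal. 76 (2013), 115--121.

\bibitem[GT]{GT} C. E. Guti\'errez, F. Tournier, \emph{Harnack inequality for a degenerate elliptic equation}, Comm. Partial Differential Equations 36 (2011), 2103--2116.

\bibitem[HZ]{HZ} Z. Hao, X. Zhang, \emph{Harnack estimates for nondivergence kinetic equations}, arXiv:2609.15534.

\bibitem[HS]{HS} H. Helson, G. Szeg\H{o}, \emph{A problem in prediction theory}, Ann. Mat. Pura Appl. 51 (1960), 107--138.

\bibitem[H]{H} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\de$ operator}, Acta Math. 113 (1965), 89--152.

\bibitem[IL]{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

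\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem[L+]{LM} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, \emph{An Aleksandrov estimate for kinetic equations with rough coefficients}, arXiv:2610.13921.

\bibitem[MM]{MM} V. Martino, A. Montanari, \emph{Graphs with prescribed the trace of the Levi form}, Ann. Univ. Ferrara 52 (2006), 371--382.

\bibitem[ML]{ML} A. Montanari, E. Lanconelli, \emph{Pseudoconvex fully nonlinear partial differential operators: strong comparison theorems}, J. Differential Equations 202 (2004), 306--331.

\bibitem[MLa]{MLa} A. Montanari, F. Lascialfari, \emph{The Levi Monge--Amp\`ere equation: smooth regularity of strictly Levi convex solutions}, J. Geom. Anal. 14 (2004), 331--353.

\bibitem[O]{O} H. Omori, \emph{Isometric immersions of Riemannian manifolds}, J. Math. Soc. Japan 19 (1967), 205--214.

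\bibitem[ST]{ST} Z. Slodkowski, G. Tomassini, \emph{Weak solutions for the Levi equation and envelope of holomorphy}, J. Funct. Anal. 101 (1991), 392--407.

\bibitem[T]{T} G. Tralli, \emph{A certain critical density property for invariant Harnack inequalities in H-type groups}, arXiv:1302.4999.

\bibitem[X]{X} C.-J. Xu, \emph{R\'egularit\'e des solutions d'\'equations aux d\'eriv\'ees partielles non lin\'eaires associ\'ees \`a un syst\`eme de champs de vecteurs}, Ann. Inst. Fourier 37 (1987), no. 2, 105--113.

\end{thebibliography}
\end{document}
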